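# The number of $d$-generator finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fixed $d\ge2$ we determine the leading term of the logarithm of the number of $d$-generator groups of order $n$. In particular, there are $p^{(\frac{d-1}{2}+o(1))a^2}$ such groups of order $p^a$, and $x^{(\frac{d-1}{2}+o(1))\log_2x}$ of order at most $x$. The second formula also gives the exact constant in the normal subgroup growth of a free group.

## 1. Introduction

Fix $d\ge 2$ and let $F$ be the free group on $x_1,\dots,x_d$. Let $f_d(n)$ be the number of isomorphism classes of groups of order $n$ that can be generated by $d$ elements. Let $\nu_d(n)$ be the number of normal subgroups of index $n$ in $F$. Then
$$f_d(n)\le \nu_d(n)\le n^d f_d(n).\tag{1}$$
Write $v_p$ for the $p$-adic valuation, $\mu(n)=\max_p v_p(n)$ and $\Omega(n)=\sum_pv_p(n)$.

### Previous results

Without a bound on the number of generators, the leading term is classical. Higman [Hi] and Sims [Si] showed that there are $p^{(2/27+o(1))a^3}$ groups of order $p^a$. Pyber [Py] showed that there are at most $n^{(2/27+o(1))\mu(n)^2}$ groups of order $n$.

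For $d$-generator groups the exponent has been known up to a constant factor.

* McIver and Neumann [MN] and Mann [Ma] proved upper and lower bounds showing that $\log_pf_d(p^a)$ has order $a^2$. The best bounds I know are those of Jaikin-Zapirain [Ja]:
$$p^{\frac{d-1}{4}a^2+o(a^2)}\le f_d(p^a)\le p^{\frac{d-1}{2}a^2+o(a^2)}.$$
(I quote these constants from memory. They are not used below.)
* For arbitrary $n$, Lubotzky [Lu] proved a conjecture of Mann and Pyber by showing that $\nu_d(n)\le n^{2(d+1)(1+\Omega(n))}$. Thus $F$ has normal subgroup growth of type $n^{\log n}$.
* Barnea and Schlage-Puchta [BS] and Hanany and Lubotzky [HL] extended this growth type to much wider classes of groups, and to characteristic subgroups. Their results do not determine the constant.

### New results

**Theorem A.** *For every $d\ge2$ and $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $n=\prod p^{a_p}$,*
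$$\Big|\log f_d(n)-\frac{d-1}{2}\sum_p a_p^2\log p\Big|\le(\varepsilon\mu(n)+C_\varepsilon)\log n .$$
*The same holds for $\nu_d(n)$.*

**Corollary B.** *Fix $d\geq 2$.*

1. *As $a\to\infty$, we have $f_d(p^a)=p^{(\frac{d-1}{2}+o(1))a^2}$, uniformly in $p$.*
2. *As $\mu(n)\to\infty$, we have $f_d(n)\le n^{(\frac{d-1}{2}+o(1))\mu(n)}$.*
3. *Both $\sum_{n\le x}f_d(n)$ and $\sum_{n\le x}\nu_d(n)$ equal $x^{(\frac{d-1}{2}+o(1))\log_2x}$.*
4. *For each $\delta>0$, the proportion of $d$-generator groups of order at most $x$ whose Sylow $2$-subgroups have order at least $x^{1-\delta}$ tends to $1$.*

The lower bound doubles the exponent previously known for $p$-groups. The upper bound shows that arbitrary finite groups obey the same constant as $p$-groups. It rests on the following estimate.

**Theorem C.** *For every $d\ge2$ and $\varepsilon>0$ there is $C_\varepsilon$ with the following property. If $G=F/N$ is finite and $M$ is a simple $\mathbb F_pG$-module, then*
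$$\dim H^2(G,M)\le\dim\operatorname{Hom}_F(N,M)\le\big((d-1)v_p(|G|)+\varepsilon\mu(|G|)+C_\varepsilon\big)\dim M .$$

Here $\operatorname{Hom}_F$ denotes $F$-equivariant homomorphisms, with $F$ acting on its normal subgroups by conjugation.

### Method

The lower bound develops the key idea of [BS], which has its roots in work of Mann and of Müller and Schlage-Puchta. One takes a class-two quotient of a deep normal subgroup. The whole group acts on its central layer through a *fixed* finite quotient, while the dimension of the layer is at least proportional to the logarithm of the index. Submodules of the layer then give many normal subgroups.

In [BS] one passes to a semisimple section of the layer, which loses a constant factor. We instead make the layer free over a truncated free algebra, with a ratio of rank to logarithmic index that does not depend on the truncation. We then count quotient modules that are far from semisimple.

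For the upper bound we count along a chief series, in the tradition of [Ma, Lu]. To obtain the coefficient $d-1$ we lift $M$ modulo a power of $p$. This imitates the role of divisible coefficients in the Gaschütz–Neubüser–Yen bound for Schur multipliers [GNY]. The upper bound uses the classification of finite simple groups. The lower bound does not.

Throughout, $C$ denotes constants depending only on $d$, and $C_\varepsilon$ denotes constants depending only on $d$ and $\varepsilon$. Dimensions are over $\mathbb F_p$ unless stated otherwise.

## 2. The lower bound

Fix $k\ge2$. Let $I$ be the augmentation ideal of $\mathbb F_p[F]$, and put
$$\Lambda=\mathbb F_p[F]/I^k=\mathbb F_p\langle y_1,\dots,y_d\rangle/(y_1,\dots,y_d)^k,\qquad y_i=x_i-1 .$$

**Lemma 2.1.** *If $r\le t\le kr$, then $\Lambda^r$ has at least $p^{(d-1)(t-r)^2/2}$ submodules of codimension $t$.*

*Proof.* Let $V$ have basis $e_1,\dots,e_t$, and put $e_i=0$ for $i>t$. Let $y_1e_i=e_{i+r}$. For $2\le j\le d$, choose $y_je_i$ arbitrarily in the span of the $e_l$ with $l\ge i+r$. There are $p^{(d-1)\binom{t-r+1}{2}}$ choices.

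Every product of $k$ of these operators vanishes, so $V$ is a $\Lambda$-module. It is generated by $e_1,\dots,e_r$, which gives a surjection $\Lambda^r\to V$.

If two choices give the same kernel, there is an isomorphism between the two modules fixing $e_1,\dots,e_r$. It commutes with $y_1$, so it fixes every $e_i$. Hence the choices coincide. ∎

The essential point of the next result is that the constant $5$ does not depend on $k$.

**Proposition 2.2.** *There is $r_0=r_0(d,k)$ such that, for every prime $p$ and every $r\ge r_0$, there is a normal subgroup $X$ of $F$, of index dividing $p^{5r}$, with an $F$-equivariant surjection $X\to\Lambda^r$.*

*Proof.* Put $R=\gamma_k(F)$, $Q=F/R$ and $S=\mathbb F_p[Q]$. Let $\mathfrak m$ be the augmentation ideal of $S$, and let $g(n)=\dim S/\mathfrak m^n$. Since $R-1\subseteq I^k$, we have $S/\mathfrak m^k=\Lambda$.

*Step 1: the graded algebra.* The graded Lie ring $\mathfrak q$ of the free nilpotent group $Q$ is a free abelian group of finite rank. Let $w_1,\dots,w_D$ be the degrees of a homogeneous basis.

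For every field $\mathbb K$, the natural map $U(\mathfrak q\otimes \mathbb K)\to\operatorname{gr}\mathbb K[Q]$ is onto. It is an isomorphism for $\mathbb K=\mathbb Q$ by [Qu]. The $n$th augmentation quotient of $\mathbb Z[Q]$ is a finitely generated abelian group, so its dimension modulo $p$ is at least its rational rank. Comparing dimensions using the Poincaré–Birkhoff–Witt theorem shows that the map is also an isomorphism for $\mathbb K=\mathbb F_p$.

Hence $\operatorname{gr}S$ is a domain, so $\mathfrak m$-adic degrees add under multiplication. Also
$$g(n)=\#\{u\in\mathbb Z_{\ge0}^D:\textstyle\sum w_iu_i<n\}.$$
Thus $g$ is independent of $p$, and $g(n)\sim cn^D$ for some $c>0$.

*Step 2: the antipode.* Let $\sigma$ be the anti-automorphism of $S$ that inverts the elements of $Q$. We claim that, for $j>2k$,
$$\operatorname{rank}\big(1-\sigma\text{ on }S/\mathfrak m^j\big)\ge g(j-2k)/2 .\tag{2}$$

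Let $z\in Q$ be the commutator $[x_1,x_2,\dots,x_2]$ of weight $k-1$. It is central, and the Magnus expansion shows that $z-1$ has degree $k-1$. So $z^2-1=(z-1)(z+1)$ has degree less than $2k$.

Let $\Phi$ be the fixed space of $\sigma$ on $S/\mathfrak m^j$. If both $s$ and $zs$ lie in $\Phi$, then $zs=z^{-1}s$, so $s\in\mathfrak m^{j-2k}/\mathfrak m^j$. Therefore
$$2\dim\Phi-g(j)\le\dim(\Phi\cap z^{-1}\Phi)\le g(j)-g(j-2k),$$
which gives (2).

*Step 3: a derivation.* The commutator $w=[x_1,x_2,\dots,x_2]\in R$ of weight $k$ satisfies $w-1\notin I^{k+1}$. By Fox's formula $w-1=\sum_i(\partial w/\partial x_i)(x_i-1)$, some $\partial w/\partial x_i$ lies outside $I^k$.

Let $\delta:F\to S$ be this Fox derivative followed by projection to $S$. Then $\delta(uv)=\delta(u)+u\delta(v)$, and $\alpha=\delta(w)$ has degree less than $k$. On $R$ the map $\delta$ is an $F$-equivariant homomorphism. Hence $\delta(R)\supseteq S\alpha$.

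*Step 4: a class-two group.* For $n>4k$ put
$$P=S/\mathfrak m^{n+k},\qquad Z=\Lambda\otimes (S/\mathfrak m^n).$$
Let $Q$ act by left multiplication on $P$, and on the *first* tensor factor of $Z$. Then $Z$ is a free $\Lambda$-module.

Define a $Q$-equivariant bilinear map $b:S\times S\to Z$ by
$$b(u,v)=u\otimes u^{-1}v\qquad(u,v\in Q).$$
It clearly vanishes if its second argument lies in $\mathfrak m^n$. The comultiplication $u\mapsto u\otimes u$ sends $\mathfrak m^{n+k}$ into $\mathfrak m^k\otimes S+S\otimes\mathfrak m^n$. So $b$ also vanishes if its first argument lies in $\mathfrak m^{n+k}$. Thus $b$ is defined on $P\times P$.

Make $B=P\times Z$ into a group by
$$(u,\zeta)(u',\zeta')=(u+u',\ \zeta+\zeta'+b(u,u')).$$
The image $\Gamma$ of $Q$ in $P^\times$ is a $p$-group of order at most $|P|$, and it acts diagonally on $B$. Define
$$\theta:F\to B\rtimes\Gamma,\qquad x_i\mapsto((\delta x_i,0),x_i),$$
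and put $X=\theta^{-1}(Z)$. This is a normal subgroup of index dividing $p^{2g(n+k)}$, and $\theta$ maps it equivariantly onto a $\Lambda$-submodule of $Z$.

*Step 5: the image is large.* For $u\in R$, the element $\theta(u)$ lies in $B$ and has first coordinate $\delta(u)$. Taking commutators shows that $\theta(X)$ contains
$$b(\alpha,s\alpha)-b(s\alpha,\alpha)\qquad\text{for all }s\in S.$$

The augmentation of $\Lambda$ induces a map $Z\to S/\mathfrak m^n$ sending $b(u,v)$ to $\sigma(u)v$. So the image $J$ of $\theta(X)$ in $S/\mathfrak m^n$ contains every element $\sigma(\alpha)(s-\sigma s)\alpha$. Since degrees add, $\sigma(\alpha)u\alpha\in\mathfrak m^n$ implies $u\in\mathfrak m^{n-2k}$. By (2),
$$\dim J\ge g(n-4k)/2 .$$

Choose $n$ minimal with $g(n-4k)\ge2r$. By Step 1, we have $2g(n+k)\le5r$ once $r\ge r_0(d,k)$. Choose a linear map $\lambda:S/\mathfrak m^n\to\mathbb F_p^r$ with $\lambda(J)=\mathbb F_p^r$. By Nakayama's lemma, $1\otimes\lambda$ maps $\theta(X)$ onto $\Lambda^r$. ∎

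**Proof of the lower bound in Theorem A.** Fix $k\ge7$. Let $a$ be large in terms of $d$ and $k$, and put $r=\lceil a/k\rceil$. Take $X$ as in Proposition 2.2 and put $t=a-\log_p|F:X|$. Then $r\le a-5r\le t\le kr$.

Submodules of codimension $t$ in $\Lambda^r$ pull back to distinct normal subgroups of index $p^a$ in $F$. By Lemma 2.1,
$$\log_p\nu_d(p^a)\ge\tfrac{d-1}{2}(a-6r)^2 .$$
Choosing $k$ large in terms of $\varepsilon$, we get, for all $p$ and $a$,
$$\log_p\nu_d(p^a)\ge\tfrac{d-1}2a^2-\varepsilon a^2-C_\varepsilon a .$$
Intersecting normal subgroups of coprime indices gives $\nu_d(n)\ge\prod_p\nu_d(p^{a_p})$. Now apply (1). ∎

## 3. Facts about finite groups

The upper bound uses the following published results.

* **(F1)** If $A$ is a faithful simple module for a finite group $Q$, then $\dim H^1(Q,A)\le\frac12\dim A$ [GH] and $\dim H^2(Q,A)\le18.5\dim A$ [GKKL, Theorem C].
* **(F2)** A nonabelian finite simple group $S$ has even order, is $2$-generated, and has soluble outer automorphism group. The order of its Schur multiplier $H_2(S)$ divides $|S|$, and $H_2(\mathrm{SL}_2(2^e))=0$ for $e\ge3$. At most two simple groups have any given order. These are standard consequences of the classification; see [GLS] for multipliers and automorphisms.
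* **(F3)** The group $\mathrm{GL}_m(p)$ has at most $p^{cdm}$ conjugacy classes of $d$-generator irreducible subgroups, where $c$ is absolute [JP].
* **(F4)** If $Q\le \mathrm{GL}_m(p)$ and $O_p(Q)=1$, then $Q$ has an abelian normal subgroup $A$ with $|Q:AE|\le(m+73)!$. Here $E$ is the product of the components of $Q$ of Lie type in characteristic $p$. This is [Co, Theorem A], applied in degree $\max(m,71)$.
* **(F5)** A soluble linear group of degree $m$ has derived length $O(\log(m+1))$ [Ne].

**Lemma 3.1.** *Let $G$ be finite and put $\mu=\mu(|G|)$. Then $G$ has a series of normal subgroups, of length $O(\log^2(\mu+2))$, in which every factor is abelian or a direct product of nonabelian simple groups.*

*Proof.* Let $H$ be a soluble section of $G$. Its Fitting subgroup has nilpotency class at most $\mu$. The quotient by the Fitting subgroup acts faithfully on the direct sum of the chief factors of $H$, each of dimension at most $\mu$. By (F5), $H$ has derived length $O(\log(\mu+2))$.

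Suppose that $G$ is insoluble. Let $G_1$ be its soluble radical. Let $G_2/G_1$ be the socle of $G/G_1$, a product of $t$ nonabelian simple groups. Let $G_3$ be the kernel of the permutation action on these $t$ factors. By (F2), $G_3/G_2$ is soluble and
$$v_2(|G/G_3|)\le v_2(t!)<t\le v_2(|G_2/G_1|).$$
So passing to $G/G_3$ at least halves $v_2(|G|)$. After $O(\log(\mu+2))$ repetitions the quotient is soluble. Refine each soluble factor by its derived series. ∎

## 4. Proof of Theorem C

The first inequality of Theorem C follows from the five-term exact sequence, since $H^2(F,M)=0$. We prove the second.

For a finite $p$-group $B$ write $\ell(B)=\log_p|B|$. Write $h^i$, $z^1$ and $\hom$ for the values of $\ell$ on $H^i$, $Z^1$ and $\operatorname{Hom}_F$. All subgroups of $F$ in this section are normal and of finite index.

Fix a simple $\mathbb F_p[F]$-module $M$ of dimension $m$, and an integer $K\ge1$. Since $F$ is free, its action on $M$ lifts to
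$$W=(\mathbb Z/p^K)^m .$$
Fix such a lift, and let $R$ be the kernel of the action on $W$. For $1\le k\le K$ put $W_k=\{w\in W:p^kw=0\}$. Then $W_k\cong(\mathbb Z/p^k)^m$ and $W_1\cong W_k/pW_k\cong M$.

### 4.1 Equivariant extensions

Let $V$ be a finite abelian $p$-group with an action of $F$, and put $U=\operatorname{Hom}(V,W)$. Consider central extensions
$$1\to W\to B\to V\to1$$
together with an action of $F$ on $B$ inducing the given actions on $W$ and $V$. Their equivalence classes form an abelian group $\mathcal E=\mathcal E(V,W)$ under Baer sum.

Forgetting the action gives an exact sequence
$$0\to H^1(F,U)\to\mathcal E\xrightarrow{\ \pi\ }H^2(V,W)^F .\tag{3}$$
Indeed, the compatible actions on $W\times V$ are
$$g(w,v)=(gw+\xi(g)(gv),\,gv),\qquad \xi\in Z^1(F,U),$$
and changing the splitting changes $\xi$ by a coboundary.

We also use the natural exact sequence
$$0\to\operatorname{Ext}_{\mathbb Z}(V,W)\to H^2(V,W)\to\operatorname{Hom}(\wedge^2V,W)\to0,\tag{4}$$
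whose last map is the commutator pairing. If $V$ is elementary abelian, taking $p$th powers identifies $\operatorname{Ext}_{\mathbb Z}(V,W)$ with $\operatorname{Hom}(V,W/pW)$. Hence, for a simple module $V=A$,
$$\ell\big(H^2(A,W)^F\big)\le\hom(A,M)+\gamma_A,\qquad\text{where }\gamma_A=\hom(\wedge^2A,M)\le\hom(A,U).\tag{5}$$
In this case $U=\operatorname{Hom}(A,M)$. Since $A$ is a cyclic module, $\hom(A,M)\le m$ and $\hom(A,U)\le\dim U=m\dim A$.

Now suppose that $Y\le X\le R$ and $X/Y=V$. For $f\in\operatorname{Hom}_F(Y,W)$, form the pushout
$$B_f=(W\times X)/\{(-f(y),y):y\in Y\}.$$
The map $\tau:f\mapsto[B_f]\in\mathcal E$ is additive. Its kernel consists of the maps that extend to elements of $\operatorname{Hom}_F(X,W)$, because such extensions correspond to equivariant retractions $B_f\to W$.

For a subgroup $\mathcal H\le\operatorname{Hom}_F(Y,W)$, let $\mathcal H^+\le\operatorname{Hom}_F(X,W)$ be its preimage under restriction. The kernel of restriction is $U^F$, so
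$$\ell(\mathcal H)-\ell(\mathcal H^+)=\ell(\tau\mathcal H)-\ell(U^F).\tag{6}$$
All of this also holds with $W_k$ in place of $W$.

**Lemma 4.1.** *If $Y\le X\le R$ and $V=X/Y$ is an abelian $p$-group, then*
$$\hom(Y,W_k)\le\hom(X,W_k)+(2d+3)\,m\,\ell(V/p^kV).$$

*Proof.* Let $X'/Y=V'=p^kV$. Pass from $X$ to $X'$ along a chief series. By (3), (5) and (6), a chief factor $A$ increases $\hom(\cdot,W_k)$ by at most $(d+2)m\dim A$. The total increase is at most $(d+2)m\,\ell(V/p^kV)$.

For $f\in\operatorname{Hom}_F(Y,W_k)$, the commutator pairing $V\times V\to W_k$ of $B_f$ vanishes on $p^kV$. So the extension of $V'$ attached to $f$ is abelian. By (3), (4) and (6), the increase from $X'$ to $Y$ is at most
$$h^1(F,\operatorname{Hom}(V',W_k))+\ell(\operatorname{Ext}_{\mathbb Z}(V',W_k))\le(d+1)m\,\ell(V'/p^kV').$$
Finally, $V'/p^kV'$ is a quotient of $V/p^kV$. ∎

### 4.2 The cost of one chief factor

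Let $A$ be a finite simple $\mathbb F_p[F]$-module, and put $\mathcal E=\mathcal E(A,W)$. Suppose that $Z\le R$ acts trivially on $A$. Let $\mathcal E_Z\le\mathcal E$ consist of the extensions on which $Z$ acts trivially, and put $\rho_A(Z)=\ell(\pi\mathcal E_Z)$. The description of $\ker\pi$ above gives
$$\mathcal E_Z\cap\ker\pi=H^1(F/Z,U),\qquad \ell(\mathcal E_Z)=h^1(F/Z,U)+\rho_A(Z).\tag{7}$$
The number $\rho_A(Z)$ can only increase as $Z$ decreases.

Define the *cost* of a chief factor $D=X/Y$ of $F$, with $X\le R$, by
$$c(D)=\begin{cases}z^1(F/Y,U)-\dim U+\rho_A(Y)-\rho_A(X)&\text{if $D\cong A$ is a $p$-group},\\ m\,v_p(|H_2(S)|)&\text{if $D\cong S^t$ is nonabelian},\\0&\text{if $D$ is an abelian $p'$-group}.\end{cases}$$

**Lemma 4.2.** *Let $D=X/Y$ be a chief factor with $X\le R$.*

1. *If $D$ is not a $p$-group, then $\hom(Y,W_k)\le\hom(X,W_k)+c(D)$ for all $k$.*
2. *If $D\cong A$ is a $p$-group and $\mathcal H\le\operatorname{Hom}_F(Y,W)$, then*
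$$\ell(\mathcal H)\le\ell(\mathcal H^+)+c(D)+\hom(A,M).$$
*The last term can be omitted if every map in $\mathcal H$ has values in $pW$.*

*Proof.* (1) Here $\operatorname{Hom}(D,W_k)=0$. Taking $F$-invariants in the five-term sequence gives an exact sequence
$$0\to\operatorname{Hom}_F(X,W_k)\to\operatorname{Hom}_F(Y,W_k)\to H^2(D,W_k)^F.$$
The last group vanishes if $D$ is a $p'$-group. If $D=S^t$ is nonabelian, it equals $\operatorname{Hom}_F(H_2(S)^t,W_k)$. This embeds in $\operatorname{Hom}(H_2(S),W_k)$, because $F$ permutes the $t$ factors transitively.

(2) An element $x\in X$ acts on $B_f$ as conjugation by the image of $(0,x)$. Hence $\tau\mathcal H\le\mathcal E_Y$, and every extension in $\tau\mathcal H\cap\mathcal E_X$ is abelian.

For such an extension $B_f$, the class $\pi[B_f]$ is the map $xY\mapsto f(x^p)+pW$ in $\operatorname{Hom}_F(A,W/pW)$. Put $\eta=0$ if all maps in $\mathcal H$ have values in $pW$, and $\eta=\hom(A,M)$ otherwise. Then
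$$\ell(\tau\mathcal H\cap\mathcal E_X)\le h^1(F/X,U)+\eta .$$
Using (7), we get
$$\ell(\tau\mathcal H)\le\ell(\tau\mathcal H\cap\mathcal E_X)+\ell(\mathcal E_Y/\mathcal E_X)\le h^1(F/Y,U)+\rho_A(Y)-\rho_A(X)+\eta .$$
Now apply (6) and the identity $h^1(F/Y,U)-\ell(U^F)=z^1(F/Y,U)-\dim U$. ∎

### 4.3 The total cost

**Lemma 4.3.** *Let $N\le R$, and take a chief series from $F$ to $N$ passing through $R$. For any set $\mathcal S$ of its factors lying below $R$,*
$$\sum_{D\in\mathcal S}c(D)\le(d-1)\,m\,v_p(|F:N|)+Cm .$$

*Proof.* Give every factor $D$ of the series, whether or not it is in $\mathcal S$, an *allowance* of $(d-1)m\,v_p(|D|)$. We must show that the total cost exceeds the total allowance by at most $Cm$. By (F2), a factor that is not a $p$-group costs no more than its allowance.

Group the other factors by their isomorphism type $A$ as $F$-modules. For each such factor in $\mathcal S$,
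$$z^1(F/Y,U)-\dim U\le(d-1)\dim U,\tag{8}$$
and the right side is its allowance. By monotonicity and (5), the terms $\rho_A(Y)-\rho_A(X)$ for all factors of type $A$ sum to at most $\hom(A,M)+\gamma_A$.

The term $\hom(A,M)$ is nonzero for at most one type, and is at most $m$. It remains to account for $\gamma_A$, *once for each type*.

Let $\operatorname{End}_F(A)=\mathbb F_{p^e}$, let $\kappa$ be the dimension of $A$ over this field, and put $Q=F/C_F(A)$. Let $A^r$ be the sum of all submodules of $U$ isomorphic to $A$. Then $r\le m$ and $\gamma_A\le\hom(A,U)=re$.

*Case 1: $p$ is odd, or $\kappa=1$.* The embedding
$$\wedge^2A\to A\otimes A,\qquad u\wedge v\mapsto u\otimes v-v\otimes u,$$
splits equivariantly. This is clear for odd $p$. If $\kappa=1$, then $Q$ is a $p'$-group and Maschke's theorem applies.

So every equivariant alternating map $A\times A\to W_1$ has the form $b(u,v)-b(v,u)$, with $b$ bilinear and equivariant. The extension with cocycle $b$ and diagonal $F$-action lies in every $\mathcal E_Z$. Hence $\rho_A(Z)\ge\gamma_A$ for every $Z$. The differences of $\rho_A$ therefore sum to at most $\hom(A,M)$, and the term $\gamma_A$ does not arise.

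*Case 2: the topmost factor of type $A$ is not in $\mathcal S$.* Its allowance is unused, and is at least $m\dim A\ge\gamma_A$.

*Case 3: $p=2$, $\kappa\ge2$, and the topmost factor $X/Y$ of type $A$ is in $\mathcal S$.* We improve (8) for this factor. Write $h^1(Q,A)=eu$. Then $u$ is an integer, and $u\le\kappa/2$ by (F1).

The group $F/Y$ has only one chief factor of type $A$, so $\hom(C_F(A)/Y,A)\le e$. Inflation–restriction gives $z^1(F/Y,A)\le e(\kappa+u+1)$. Since $Z^1$ is left exact,
$$z^1(F/Y,U)\le re(\kappa+u+1)+d(\dim U-re\kappa).$$
Equivalently,
$$z^1(F/Y,U)-\dim U\le(d-1)\dim U-re\big((d-1)\kappa-u-1\big).$$
This saves at least $re\ge\gamma_A$ unless $(d-1)\kappa-u\le1$. That inequality forces
$$d=2,\qquad\kappa=2,\qquad u=1.$$
Call such a type *exceptional*.

For an exceptional type, $Q\le\mathrm{GL}_2(2^e)$ is irreducible, so $O_2(Q)=1$. Since $H^1(Q,A)\ne0$, it also has no nontrivial normal subgroup of odd order. Hence $Q$ embeds in $\mathrm{PGL}_2(2^e)$ and has trivial Fitting subgroup. By Dickson's list of subgroups, $Q\cong\mathrm{SL}_2(2^{e'})$ for some $e'\geq2$.

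By Steinberg's tensor product theorem, the two-dimensional absolutely simple modules of this group in characteristic $2$ are the Galois conjugates of the natural module. Hence $e'=e$, and the type $A$ is determined by $C_F(A)$.

There are boundedly many exceptional types with $e=2$, since $F$ has at most $60^2$ homomorphisms to $\mathrm{SL}_2(4)$. Each has $\gamma_A\le2m$.

Distinct exceptional types give distinct maximal normal subgroups of $F/N$ with nonabelian quotient. So $F/N$ maps onto the direct product of the corresponding groups $Q$. By the Jordan–Hölder theorem, we can assign to each exceptional type with $e\ge3$ its own factor $\mathrm{SL}_2(2^e)$ of the series. By (F2) that factor costs nothing. Its allowance is $me\ge\gamma_A$, and it has not been used elsewhere. ∎

### 4.4 Completion of the proof

Let $G=F/N$ and $M$ be as in Theorem C. Put $a=v_p(|G|)$ and $\mu=\mu(|G|)$. Fix an integer $T\ge2$, to be chosen in terms of $d$ and $\varepsilon$.

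**Step 1: a first bound.** Take $K=1$, so that $W=M$ and $N\le R$. By the five-term sequence and (F1),
$$\hom(R,M)\le h^1(F,M)+h^2(F/R,M)\le(d+19)m.$$
Apply Lemma 4.2 along a chief series from $R$ to $N$, always with $\mathcal H=\operatorname{Hom}_F(Y,M)$. At most $a/m$ factors are isomorphic to $M$, so the terms $\hom(A,M)$ sum to at most $a$. Lemma 4.3 gives
$$\hom(N,M)\le(d-1)ma+a+Cm .\tag{9}$$
If $m\ge T$, it follows that $\hom(N,M)/m\le(d-1)a+a/T+C$. From now on assume that $m<T$.

**Step 2: choosing the lift.** Let $L=O(\log^2(\mu+2))$ be an integer bounding the length of the series in Lemma 3.1. Put
$$b=T(L+1),\qquad K=b^T.$$
Let $W$ and $R$ now correspond to this $K$, and put $N'=N\cap R$. Since $F/R\le\mathrm{GL}_m(\mathbb Z/p^K)$, we have $v_p(|F:R|)\le m^2K$. As $N/N'$ embeds in $F/R$,
$$v_p(|F:N'|)\le a+m^2K,\qquad\hom(N,M)\le\hom(N',M)+m^3K.\tag{10}$$
Applying (9) to the group $F/R$ gives
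$$\hom(R,W)\le K\hom(R,M)\le Cm^3K^2 .\tag{11}$$

**Step 3: choosing a scale.** The group $R/N'\cong RN/N$ is a normal subgroup of $G$. Intersect it with the series of Lemma 3.1, and split each abelian factor into its $p$-part and $p'$-part. After further refinement, we obtain an $F$-invariant series from $R$ to $N'$ whose factors are

* at most $L$ abelian $p$-groups $V_j$, and
* chief factors that are not $p$-groups.

Decompose all the $V_j$, as abelian groups, into cyclic groups of orders $p^{c_1},p^{c_2},\dots$. Then $\sum c_l\le a$. The $T$ intervals $(b^i,b^{i+1}]$, for $0\le i<T$, are disjoint. So there is $s=b^i$ with
$$\sum_{s<c_l\le bs}c_l\le a/T.$$

Put $k_0=1+sL$. Then $k_0\le bs/T<K$. We claim that
$$\sum_j\ell\big(p^sV_j/p^{s+k_0}V_j\big)\le 2a/T.\tag{12}$$
Indeed, a cyclic summand of order $p^c$ contributes nothing if $c\le s$. It contributes at most $c$ if $s<c\le bs$, and at most $k_0\le c/T$ if $c>bs$.

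Split each $V_j$ into its *top* $V_j/p^sV_j$ and its *tail* $p^sV_j$.

**Step 4: ascending the series.** We move from $N'$ up to $R$, bounding $\hom(\cdot,W_k)$. We start with $k=1$ and increase $k$ by $s$ at each top. Thus $k\le k_0$ throughout. Let $X/Y$ be the next factor.

*If $X/Y$ is a chief factor that is not a $p$-group*, apply Lemma 4.2(1).

*If $X/Y$ is a tail*, apply Lemma 4.1. By (12), all tails together contribute at most $2(2d+3)ma/T$.

*If $X/Y$ is a top*, refine it to a chief series $X=X_0>\dots>X_t=Y$. Put
$$\mathcal H_i=\{f\in\operatorname{Hom}_F(X_i,W):f(Y)\subseteq W_k\}.$$
Then $\mathcal H_t=\operatorname{Hom}_F(Y,W_k)$ and $\mathcal H_{i-1}=\mathcal H_i^+$. Since $X/Y$ has exponent dividing $p^s$, every map in every $\mathcal H_i$ has values in $W_{k+s}$. This lies in $pW$, because $k+s\le k_0<K$. The sharper form of Lemma 4.2(2) therefore gives
$$\hom(Y,W_k)\le\hom(X,W_{k+s})+\sum_{i=1}^tc(X_{i-1}/X_i).$$

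Add these inequalities, and bound the sum of the costs by Lemma 4.3. We obtain
$$\hom(N',M)\le\hom(R,W)+(d-1)m\,v_p(|F:N'|)+Cm+Cma/T .$$
By (10), (11) and $m<T$,
$$\hom(N,M)/m\le(d-1)a+Ca/T+CT^2K^2 .$$
By Step 1, this inequality also holds when $m\ge T$.

Choose $T$ with $C/T\le\varepsilon/2$, and recall that $a\le\mu$. For this fixed $T$, the number $K$ is bounded by a polynomial in $\log(\mu+2)$. So $CT^2K^2\le\varepsilon\mu/2+C_\varepsilon$. This proves Theorem C. ∎

## 5. The upper bound

Let $n>1$ and put $\mu=\mu(n)$.

**Lemma 5.1.** *Let $q=p^m$ divide $n$. Up to isomorphism, there are at most $q^{C\sqrt\mu}$ simple $\mathbb F_p[F]$-modules of dimension $m$ on which $F$ acts through a group of order dividing $n$.*

*Proof.* There are at most $p^{dm^2}=q^{dm}$ modules of dimension $m$ altogether. So we may assume that $\sqrt\mu<m\le\mu$.

Let $Q\le\mathrm{GL}_m(p)$ be the image of $F$, and take $A$ and $E$ as in (F4). By Clifford's theorem $A$ acts semisimply, so $|A|<p^m$.

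A simple group $S$ of Lie type in characteristic $p$ satisfies $|S|\le p^{Cv_p(|S|)}$. By (F2), its perfect central extensions have order at most $|S|^2$. Hence $|E|\le p^{C\mu}$, and
$$\log_p|Q|\le C\big(m\log(m+1)+\mu\big)\le Cm\sqrt\mu .$$
The module is determined by a representative $Q$ of a conjugacy class of irreducible subgroups, together with $d$ elements of $Q$. Now apply (F3). ∎

**Proof of the upper bound in Theorem A.** We count chief series
$$F=N_0>N_1>\dots>N_l,\qquad |F:N_l|=n.$$
The orders $q_i=|N_{i-1}/N_i|$ form an ordered factorization of $n$. There are at most $n^2$ such factorizations, by induction and the inequality $\sum_{j\ge2}j^{-2}<1$. Fix one. Given $X=N_{i-1}$ and $q=q_i$, we count the choices for $Y=N_i$.

Suppose first that $X/Y\cong S^t$ is nonabelian. By (F2), there are at most $2\log_2q$ possible isomorphism types, and $t\le\mu$. The subgroup $Y$ is the intersection of $X$ with the kernel of a homomorphism $F\to\operatorname{Aut}(S^t)$. Moreover,
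$$|\operatorname{Aut}(S^t)|\le|S|^{2t}\,t!\le q^{2+\log_2\mu}.$$
So there are at most $q^{C\sqrt\mu}$ choices for $Y$.

Suppose next that $q=p^m$. Then $Y$ is the kernel of an equivariant map from $X$ to a simple $\mathbb F_p[F/X]$-module of dimension $m$. By Lemma 5.1 and Theorem C, the number of choices is at most
$$q^{(d-1)v_p(|F:X|)+\varepsilon\mu+C_\varepsilon+C\sqrt\mu}.$$

For each prime $p$, put $u_i=v_p(|F:N_i|)$. This sequence is nondecreasing from $0$ to $a_p$, so
$$\sum_i u_{i-1}(u_i-u_{i-1})\le a_p^2/2 .$$
Multiplying the numbers of choices and using $\prod q_i=n$, we get
$$\log\nu_d(n)\le\frac{d-1}2\sum_pa_p^2\log p+\big(\varepsilon\mu+C_\varepsilon+C\sqrt\mu+2\big)\log n .$$
Since $C\sqrt\mu\le\varepsilon\mu+C_\varepsilon$ and $\varepsilon$ is arbitrary, this and (1) complete the proof of Theorem A. ∎

**Proof of Corollary B.** Part (1) is immediate. Part (2) follows from $\sum_pa_p^2\log p\le\mu(n)\log n$.

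For the upper bound in (3), use $\mu(n)\le\log_2x$ and sum over $n\le x$. For the lower bound, take the largest power of $2$ not exceeding $x$.

For (4), suppose that $n\le x$ and $2^{v_2(n)}<x^{1-\delta}$. Then $\mu(n)\le\theta\log_2x$, where $\theta=\max(1-\delta,1/\log_23)<1$. By Theorem A, such orders account for at most $x^{(\theta(d-1)/2+o(1))\log_2x}$ groups. By (3), this is a vanishing proportion of the total. ∎

The coefficient $d-1$ in Theorem C is best possible for each prime $p$. With a smaller coefficient, the count above for $n=p^a$ would contradict the lower bound of Section 2.
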